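\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\K{\mathbb K}\def\F{\mathbb F}
\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\ii{\sqrt{-1}}
\DeclareMathOperator{\diag}{diag}

\title[Proper holomorphic maps beyond the first rank gap]
{Proper holomorphic maps between bounded symmetric domains beyond the first rank gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon\Omega\to\Omega'$ be a proper holomorphic map between bounded
symmetric domains of ranks $q\ge3$ and $q'$, each of type I, II or III. We show
that if $q'<(r+1)q-\binom{r+1}{2}$ and $q\ge\binom r2+2$, then $f$ arises from
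a totally geodesic embedding of multiplicity at most $r$ by adding a
holomorphic diagonal block and projecting onto a boundary component. No
boundary regularity is assumed, and the bound on $q'$ is sharp for every $r$.
From the case $r=1$ we extend a theorem of Kim, Mok and Seo to all pairs of
irreducible domains. The case $r=2$ covers $q'\le 3q-4$, and classifies the maps
at the critical rank $q'=2q-1$. The proof factors the Gram kernel of a boundary
moduli map, and recovers $f$ from this factorization by symplectic reduction.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes the proper holomorphic maps between irreducible bounded
symmetric domains when the rank of the target may be several times the rank of
the source. Throughout, $q$ is the rank of the source $\Omega$ and $q'$ is the
rank of the target $\Omega'$.

For unit balls, the subject goes back to Poincar\'e and Alexander. Maps from
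$\mathbb B^n$ to $\mathbb B^N$ with some boundary regularity are linear for
$N<2n-1$ (Faran \cite{Fa}, Huang \cite{Hu}). Huang--Ji \cite{HJ} classified the
rational maps for $N=2n-1$, and further gaps were found by Huang--Ji--Xu
\cite{HJX}, Huang--Ji--Yin \cite{HJY} and Gao--Ng \cite{GN2}.

In higher rank, Tsai \cite{Ts} proved that $q\ge\max(q',2)$ forces $q=q'$ and
makes $f$ a totally geodesic embedding. After work of Ng \cite{Ng},
Kim--Zaitsev \cite{KZ} and Chan \cite{Ch} on type I domains, Kim--Mok--Seo
\cite{KMS} treated the range $q'<2q-1$. They showed that $f$ is the product of
a standard embedding and a holomorphic map if the two domains have the same
type, or if $\Omega$ has type III and $\Omega'$ has type I. They proved
nonexistence for three other pairs of types, and left open the maps from types
I and III to type II.

At $q'=2q-1$ this conclusion fails, as Seo's examples show \cite{S1,S2}. Kim
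\cite{Ki} proved that, for type I domains with $3\le q\le q'\le2q-1$, a proper
map which is $C^\infty$ up to the boundary is either rational or such a
product. Gao \cite{Ga} recently obtained higher gaps for a different class of
maps, those holomorphic near the closed domain and preserving the Shilov
boundary. Our aim is a structure theorem beyond $q'=2q-2$ that assumes only
properness.

A domain of type III, I or II is the domain $\Omega(E)$ attached to a
skew-Hermitian space $E$ over $\R$, $\C$ or $\mathbb H$ respectively. Its rank is
the Witt index of $E$. Let $\Omega=\Omega(E)$ and $\Omega'=\Omega(E')$, with $E$
defined over $\K$ and $E'$ over $\F$. We use three kinds of maps, defined in
Section~\ref{prelim}:
\begin{itemize}
\item the block diagonal embedding
$\imath\colon\Omega(E_1)\times\Omega(E_2)\to\Omega(E_1\oplus E_2)$;
\item the totally geodesic embedding
$\rho_B\colon\Omega(E)\to\Omega(E\otimes_\K B)$ given by a Hermitian
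$(\K,\F)$-bimodule $B$, whose \emph{multiplicity} is $m=\dim_\F B$;
\item the projection $\pi_R\colon\Omega(\hat E)\to\Omega(R^\perp/R)$ onto the
boundary component given by an isotropic subspace $R\subset\hat E$.
\end{itemize}
Between type I domains, $\rho_B(Z)=\diag(Z,\dots,Z,Z^t,\dots,Z^t)$ with $m$
blocks, and up to automorphisms
\begin{equation}\label{schur}
\pi_R(W)=W_{22}+W_{21}(I-W_{11})^{-1}W_{12},
\end{equation}
where $W_{11}$ is a square block of size $\dim R$.

\begin{Thm}\label{main}
Let $\Omega$ and $\Omega'$ be of types I, II or III, not necessarily the same,
with $q\ge3$. Let $r\ge1$ be an integer such that
\begin{equation}\label{range}
q\ge\binom r2+2,\qquad q'<(r+1)q-\binom{r+1}2 .
\end{equation}
Then every proper holomorphic map $f\colon\Omega\to\Omega'$ has the form
\begin{equation}\label{form}
f=\pi_R\circ\imath\circ(\rho_B\times F_2).
\end{equation}
Here $\rho_B$ has multiplicity $m$ with $1\le m\le r$, the map
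$F_2\colon\Omega\to\Omega(E_2)$ is holomorphic, and
$R\subset(E\otimes B)\oplus E_2$ is an isotropic subspace with
$\dim R\le\binom m2$ and $R^\perp/R\cong E'$. The domain $\Omega(E_2)$ may be a
point. Moreover,
\begin{equation}\label{incid}
(\ell\otimes B)\cap R^\perp\ne0\quad\text{for every isotropic line }\ell\subset E.
\end{equation}
\end{Thm}

Conversely, a map \eqref{form} satisfying \eqref{incid} is proper provided $R$
meets no $\ell\otimes B$ (Lemma~\ref{proper}). The bound on $q'$ is sharp for
every $r$ (Proposition~\ref{sharp}). We do not claim that the lower bound on $q$
is optimal, and we do not treat $q=2$, $q'\ge3$.

For $r=1$ we have $R=0$. This leads to \cite[Theorem 1.2]{KMS} with no
restriction on the types.

\begin{Thm}\label{first}
Let $\Omega$ and $\Omega'$ be arbitrary irreducible bounded symmetric domains
with $2\le q'<2q-1$. Every proper holomorphic map $f\colon\Omega\to\Omega'$ has
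the form $\imath\circ(F_1\times F_2)$, where
$\imath\colon\Omega_1'\times\Omega_2'\to\Omega'$ is a totally geodesic
embedding, $F_1\colon\Omega\to\Omega_1'$ is a totally geodesic embedding taking
minimal discs to minimal discs, and $F_2\colon\Omega\to\Omega_2'$ is
holomorphic.
\end{Thm}

We call such maps \emph{diagonal}. For $r=2$, Theorem~\ref{main} applies
whenever $q\ge3$ and $q'\le3q-4$. At the first new rank it gives the following.

\begin{Thm}\label{critical}
Let $\Omega$ and $\Omega'$ be of types I, II or III, with $q\ge3$ and $q'=2q-1$.
A proper holomorphic map $f\colon\Omega\to\Omega'$ is either diagonal or of the
form $\pi_R\circ\rho$, where $\rho$ is a totally geodesic embedding into a
domain of rank $2q$ and $\dim R=1$.

If $p>q\ge3$, then up to automorphisms there are exactly two non-diagonal
proper holomorphic maps $D^I_{p,q}\to D^I_{2p-1,2q-1}$. One of them is Seo's
generalized Whitney map.
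\end{Thm}

We also roughly double the range of one nonexistence statement in
\cite[Theorem 1.3]{KMS}.

\begin{Thm}\label{nonex}
If $n\ge6$ and $q'<4[n/2]-3$, there is no proper holomorphic map
$D^{II}_n\to D^{III}_{q'}$. The bound is sharp for even $n$.
\end{Thm}

Our starting point is the moduli map of Mok--Tsai \cite{MT}, which is also that
of \cite{Ts,KMS}. We extract from it a rational map $\nu$ from isotropic lines
of $E$ to isotropic vectors of $E'$ which preserves orthogonality. The
derivative of the Gram kernel of $\nu$ at orthogonal pairs is a positive kernel
of some rank $m$. Along an isotropic flag, the span of $\nu$ grows by at least
$\min(j,m)$ at the $j$-th step, and \eqref{range} forces a step at which it grows
by exactly $m$. This one step determines $\nu$ globally. Symplectic reduction
then produces $F_2$.

Several ideas have precedents. Looking for a minimal increment is modeled on
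the study of the indices $i_r$ in \cite{KMS}. Orthogonality and hyperplane
restriction were used systematically by Gao--Ng \cite{GN1,GN2}. A positive
factorization of a boundary derivative, combined with the Hopf lemma, appears in
\cite{Ga}. Differentiating with respect to the subspace, as in
Proposition~\ref{lift}, is familiar from lifting problems for hyperplane sections
\cite{Gr}. Lemma~\ref{redheffer} adapts a standard argument for Redheffer's linear
fractional transformations \cite{Re}. We use no result proved in \cite{KMS}.

Section~\ref{prelim} fixes the models. Section~\ref{moduli} constructs $\nu$, and
Section~\ref{flags} carries out the dimension count. Section~\ref{rigid}
determines $\nu$, and Section~\ref{recover} recovers $f$ from it. The theorems are
proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Hermitian symmetric spaces}
We refer to \cite{Sa,Wo} for this subsection. Let $E$ be a right vector space over
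$\K\in\{\R,\C,\mathbb H\}$ with a nondegenerate form $h$ such that
\[
h(w\kappa_1,u\kappa_2)=\bar\kappa_1h(w,u)\kappa_2,\qquad
h(u,w)=-\overline{h(w,u)}.
\]
Let $G$ be its isometry group. Extend the symplectic form
$\omega=\operatorname{Re}h$ bilinearly to $E_\C=E\otimes_\R\C$, and put
$H(v)=-\ii\,\omega(\bar v,v)$. A \emph{Lagrangian} will mean a complex
Lagrangian subspace of $E_\C$ which is stable under $\K$. We write a real subspace
in place of its complexification when no confusion can arise.

The domain $\Omega(E)$ consists of the Lagrangians on which $H>0$. For
$E=\R^{2n}$, $\C^{p,q}$ and $\mathbb H^n$ it is $D^{III}_n$, $D^I_{p,q}$ and
$D^{II}_n$. It is a point if $E$ has no isotropic vector. Its compact dual $X$ is
a $G^\C$-orbit of Lagrangians and has Picard number one.

Fix $x_0\in\Omega(E)$. The closure of $\Omega(E)$ consists of the Lagrangians on
which $H\ge0$, and these are graphs of contractions $x_0\to\bar x_0$. The $H$-null
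vectors of such an $x$ form $(x\cap E)_\C$, and $x$ is a boundary point exactly when
$x\cap E\neq0$. By the maximum principle, $x\cap E$ is constant along a holomorphic
map from a connected manifold into $\overline{\Omega(E)}$.

Let $L\subset E$ be isotropic and let $g$ be a positive definite Hermitian form on
$L$. There is an isometry $J$ with $J^2=-1$ such that $h(w,Ju)$ is positive
definite on $E$ and equals $g(w,u)$ on $L$. For $z\in\Omega((L+JL)^\perp)$ put
\begin{equation}\label{disc}
L_\tau=(1+\tau J)L_\C,\qquad x_\tau=L_\tau\oplus z .
\end{equation}
As $\tau$ runs over $\mathbb P^1$, $x_\tau$ describes a rational curve in $X$. It
lies in $\Omega(E)$ for $\operatorname{Im}\tau>0$. For real $\tau$, the space $L_\tau$ is
the complexification of an isotropic subspace of $E$.

\subsection{Embeddings and projections}
A \emph{Hermitian bimodule} is a finite-dimensional right $\F$-space $B$ with a
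positive definite Hermitian form $(\,,)$ and a left action of the real algebra
$\K$ by $\F$-linear maps such that $(\kappa b,b')=(b,\bar\kappa b')$. The space
$V=E\otimes_\K B$ is skew-Hermitian over $\F$, with
\[
h_V(w\otimes b,u\otimes b')=(b,h(w,u)b').
\]
For a $\K$-stable subspace $C$ of $E$ or $E_\C$ write $V(C)=C\otimes B$. Then
$V(C)^\perp=V(C^\perp)$. We set $\rho_B(x)=V(x)$ and $\imath(x_1,x_2)=x_1\oplus x_2$.

For an isotropic subspace $R$ and any Lagrangian $x$, the \emph{reduction}
$\pi_R(x)=((x\cap R^\perp)+R)/R$ is a Lagrangian of $R^\perp/R$. It varies
continuously, or holomorphically, with $x$ as long as $\dim(x\cap R)$ is constant.
It is positive when $x$ is.

\subsection{The moduli space of maximal characteristic subdomains}
Let $\cN$ be the manifold of nonzero isotropic vectors of $E$, so that
$T_u\cN=\{\dot u: h(u,\dot u)\in\R\}$. Let $M=\cN/\K^*$ be the manifold of isotropic
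lines. It is a Zariski dense real form of the rational homogeneous manifold $\cM$ of
isotropic free rank one $\K_\C$-submodules $\sigma\subset E_\C$. The nonempty sets
$\Omega_\sigma=\{x\in\Omega:x\supset\sigma\}$ are the maximal characteristic
subdomains of $\Omega$. Let $\cM^+=\{\sigma:\Omega_\sigma\ne\emptyset\}$. We need
the following result of \cite[\S2]{MT}; see also \cite[\S2.1]{KMS}.

\begin{Thm}[Mok--Tsai]\label{MT}
If $q\ge2$, every meromorphic function on $\cM^+$ extends to a rational function on $\cM$.
\end{Thm}

\emph{General} will mean outside a set of measure zero, and Fubini's theorem will be
used without comment. Our parameter spaces are connected real algebraic manifolds.
The dimensions we consider are ranks of matrices with rational entries, so they
are constant at general points.

\begin{Lem}\label{proper}
A map $f$ of the form \eqref{form} is proper if it satisfies \eqref{incid} and
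$V(\ell)\cap R=0$ for every $\ell\in M$.
\end{Lem}

\begin{proof}
Let $x_n\to x\in\partial\Omega$ and let $\ell\subset x\cap E$. Choose
$\sigma_n\subset x_n$ with $\sigma_n\to\ell$. The condition
$V(\sigma)\cap R^\perp\ne0$ is Zariski closed and holds on $M$, so it holds on $\cM$.
Unit vectors in $V(\sigma_n)\cap R^\perp$ subconverge to a vector of $V(\ell)_\C$,
which does not lie in $R_\C$. Its class is a nonzero $H$-null vector in any limit of
the corresponding $f(x_n)$. So $f(x_n)$ cannot converge in $\Omega'$.
\end{proof}

\section{Induced moduli map}\label{moduli}

In Sections~\ref{moduli}--\ref{recover}, $f\colon\Omega(E)\to\Omega(E')$ is a proper
holomorphic map and $q\ge3$. The forms on $E'$ are $h'$ and $\omega'$. Spans and
dimensions are taken over $\K$ in $E$, and over $\F$ in $E'$ and in bimodules.

\begin{Lem}\label{nu}
There is a nonzero rational map $\nu\colon M\dashrightarrow E'$ whose complexification
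satisfies $\nu(\sigma)\in f(x)$ whenever $\sigma\subset x\in\Omega$ and $\nu$ is
holomorphic at $\sigma$.
\end{Lem}

\begin{proof}
For $\sigma\in\cM^+$ put $f^\sharp(\sigma)=\bigcap_{x\in\Omega_\sigma}f(x)$. Near
$\sigma_0$, choose a holomorphic family $\gamma(\sigma)\in G^\C$ with
$\gamma(\sigma)\sigma_0=\sigma$ and $\gamma(\sigma_0)=1$. By the identity theorem,
$f^\sharp(\sigma)$ is the intersection of the $f(\gamma(\sigma)x)$ for $x$ in a small
open subset of $\Omega_{\sigma_0}$. It is thus cut out by linear equations with
holomorphic coefficients. Off a proper analytic subset it therefore agrees with a
meromorphic map to a Grassmannian. By Theorem~\ref{MT} this map extends to a rational
map on $\cM$, still denoted $f^\sharp$.

Take a general pair $(L,J)$ as in \eqref{disc} with $\dim L=1$. For
$\operatorname{Im}\tau>0$, the subdomain $\Omega_{L_\tau}$ consists of the points
$L_\tau\oplus z$. Choose $z_1,\dots,z_n$ such that
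$\bigcap_if(L_\tau\oplus z_i)=f^\sharp(L_\tau)$ for $\tau$ outside a discrete set. In
graph coordinates this intersection is the kernel of a bounded holomorphic matrix
function of $\tau$. Apply Fatou's theorem, and apply the boundary uniqueness theorem to
a nonzero minor of maximal size. For almost every real $\tau$ the vertical limits $y_i$
of $f(L_\tau\oplus z_i)$ exist and their intersection has unchanged dimension. So it
equals $f^\sharp(L_\tau)$.

By Montel's theorem, the $y_i$ are values of one holomorphic map from
$\Omega((L+JL)^\perp)$ to $\overline{\Omega'}$. They lie in $\partial\Omega'$ since $f$
is proper. Hence they have a nonzero real vector in common. Thus
\[
N(\ell):=f^\sharp(\ell)\cap E'\ne0\quad\text{for general }\ell\in M.
\]
This space is defined by linear equations with rational coefficients, so it has a
nonzero rational section $\nu$. The relation $\nu(\sigma)\in f^\sharp(\sigma)$ extends
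from $M$ to $\cM$. This proves the assertion for general pairs $(\sigma,x)$, and the
rest follows by continuity.
\end{proof}

We regard $\nu$ as a function on $\cN$, and call a vector \emph{regular} if $\nu$ is
defined and nonzero there. Isotropic subspaces of $E$ are tacitly assumed to contain
regular vectors. For such a subspace $L$, let $W(L)\subset E'$ be the span of $\nu(L)$.

\begin{Lem}\label{julia}
The space $W(L)$ is isotropic. For $g$ and $J$ as in \eqref{disc}, the formula
\[
\Phi_g(\nu(w),\nu(u))=h'(\nu(w),d\nu_u(Ju))
\]
defines a positive definite Hermitian form on $W(L)$.
\end{Lem}

\begin{proof}
For regular $u_a\in L$ and $c_a\in\F$, put $y(\tau)=\sum_a\nu(u_a+\tau Ju_a)c_a$. This
function is holomorphic near $0$, is real for real $\tau$, and lies in $f(x_\tau)$ for
$\operatorname{Im}\tau>0$. Any two such functions are therefore $\omega'$-orthogonal
for all small $\tau$. Since the $c_a$ are arbitrary, they are $h'$-orthogonal for real
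$\tau$. At $\tau=0$ this shows that $W(L)$ is isotropic. Differentiating at $\tau=0$
shows that the kernel $h'(\nu(w),d\nu_u(Ju))$ is Hermitian. It respects linear relations
among the $\nu(w)$, so it descends to $W(L)$.

In graph coordinates centered at $f(x_{\ii})$, the Schwarz lemma gives
$\|f(x_{\ii t})\|\le(1-t)/(1+t)$ for $0<t<1$. Hence
$H(y(\ii t))\ge ct\,|y(\ii t)|^2$ for some $c>0$. On the other hand,
\[
H(y(\ii t))=2t\,\omega'(y(0),y'(0))+O(t^2)=2t\,\Phi_g(y(0),y(0))+O(t^2).
\]
So $\Phi_g$ is positive definite.
\end{proof}

Thus $K(w,u)=h'(\nu(w),\nu(u))$ vanishes wherever $h(w,u)=0$. The function $h$ is a
submersion on $\cN\times\cN$ at linearly independent pairs. At an independent
orthogonal pair of regular vectors we therefore have $dK=A(w,u)\circ dh$ for a unique
real-linear map $A(w,u)\colon\K\to\F$. It satisfies
\begin{gather}
A(w\kappa_1,u\kappa_2)(\bar\kappa_1\kappa\kappa_2)=A(w,u)(\kappa),\qquad
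A(u,w)(\bar\kappa)=\overline{A(w,u)(\kappa)},\label{sym}\\
\Phi_g(\nu(w),\nu(u))=A(w,u)(g(w,u)).\label{Phi}
\end{gather}
If $\dim L\ge2$, passing to the limit in \eqref{Phi} defines a positive semidefinite
form $\Phi_g$ on $W(L)$ for every positive semidefinite $g$.

\begin{Def}
Let $L$ be isotropic with $\dim L\ge2$. A \emph{factorization} on $L$ is a Hermitian
bimodule $B_L$ together with a rational map $\beta_L\colon L\dashrightarrow B_L$ whose
values span $B_L$ and which satisfies
\[
\beta_L(u\kappa)=\kappa^{-1}\beta_L(u),\qquad
A(w,u)(\kappa)=(\beta_L(w),\kappa\beta_L(u)).
\]
\end{Def}

A factorization is unique up to a unique isometry, since its Gram kernel is
prescribed. If one exists, \eqref{Phi} says that the $\nu(u)$ have the same Gram kernel
for $\Phi_g$ as the $u\otimes\beta_L(u)$ have for $g\otimes(\,,)$. Both forms are
definite. Hence
\begin{equation}\label{embed}
\nu(u)\mapsto u\otimes\beta_L(u)\ \text{ extends to a linear injection }\
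W(L)\to L\otimes B_L .
\end{equation}

\begin{Lem}\label{gram}
Let $C$ be isotropic with $2\le\dim C\le q-1$. Then $C$ has a factorization, defined at
all its regular vectors, and $\dim B_C\le\dim W(L)/W(C)$ for every isotropic
$L=C\oplus v\K$. For regular $u$, the quantity $(\beta_C(u),\kappa\beta_C(u))$ is
independent of the subspace $C\ni u$.
\end{Lem}

\begin{proof}
Let $\lambda$ be the linear functional on $L$ with kernel $C$ and $\lambda(v)=1$. Put
$\Phi=\Phi_g$ for $g(w,u)=\overline{\lambda(w)}\lambda(u)$. By \eqref{Phi},
$W(C)\subset\ker\Phi$. For $u\in C$ let $\beta_C(u)$ be the class of $d\nu_u(v)$ in
$W(L)/\ker\Phi$, and let $B_C$ be the span of these classes. Differentiating
\[
\Phi(\nu(w+sv),\nu(u+tv))=A(w+sv,u+tv)(st)
\]
in $s$ and $t$ gives $(\beta_C(w),\beta_C(u))=A(w,u)(1)$. By \eqref{sym},
\[
(\beta_C(w),\beta_C(u\kappa^{-1}))=A(w,u)(\kappa)
=(\beta_C(w\bar\kappa^{-1}),\beta_C(u)).
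\]
So $\beta_C(u)\mapsto\beta_C(u\kappa^{-1})$ extends to an $\F$-linear operator. It is
real-linear in $\kappa$ and makes $B_C$ a Hermitian bimodule.

For the last statement, take $v_1\in C\setminus u\K$ and $v_2\in u^\perp$. Then
\[
h'(\nu(u+tv_1),d\nu_u(v_2))=t\,(\beta_C(u+tv_1),h(v_1,v_2)\beta_C(u)).
\]
Hence $h'(d\nu_u(v_1),d\nu_u(v_2))=(\beta_C(u),h(v_1,v_2)\beta_C(u))$. If $v_2$ lies in a
second subspace $C'\ni u$, skew-Hermitian symmetry gives the same formula with
$\beta_{C'}$. This proves the statement when $C$ and $C'$ are not orthogonal. Otherwise,
compare both with a third subspace through $u$ which is orthogonal to neither.
\end{proof}

We may therefore define $B_{u\K}$ as the span of $\K\beta_C(u)$ for any such $C$. An
inclusion $D\subset C$ of isotropic subspaces of dimension at most $q-1$ induces an
isometric inclusion of bimodules $B_D\subset B_C$, compatible with the maps $\beta$.

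\section{Isotropic flags in the moduli space}\label{flags}

For a general isotropic $L$ of dimension $j$, put
\[
s_j=\dim W(L),\qquad d_j=s_j-s_{j-1},\qquad m_j=\dim B_L\quad(j\le q-1),
\]
with $s_0=0$. Let $m=m_{q-1}$. Since $W(L)$ is isotropic,
\begin{equation}\label{sum}
d_1+\dots+d_q=s_q\le q'.
\end{equation}
If $L$ has a factorization and $C=\ker\lambda$ is a general hyperplane of $L$, then
\eqref{embed} gives a linear map
\begin{equation}\label{quot}
W(L)/W(C)\longrightarrow B_L,\qquad \nu(u)\longmapsto\lambda(u)\beta_L(u).
\end{equation}
Its image contains $B_C$. To see this, take $u=c+tv$ with $c\in C$ and $\lambda(v)=1$,
divide by $t$, and let $t\to0$.

\begin{Lem}\label{count}
We have $m_1\ge1$, and the $m_j$ increase strictly until they reach $m$. Moreover,
$d_j\ge m_{j-1}$ for $2\le j\le q$, and $d_j\ge\min(j,m)$ for $1\le j\le q$.
\end{Lem}

\begin{proof}
We have $d_1=1$, and $m_1\ge1$ by \eqref{embed}. Suppose $m_i=m_{i+1}$, and take a general
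flag $C\subset L$ of dimensions $i$ and $q-1$. Then $\beta_L(u)\in B_{C+u\K}=B_C$ for
general $u\in L$. So $m_i=m$.

For $2\le j\le q-1$, the map \eqref{quot} gives $d_j\ge m_{j-1}$. If $m_j=m_{j-1}$, this
says $d_j\ge m$. If $m_j>m_{j-1}$, the image of \eqref{quot} is not contained in the
bimodule $B_C$, so $d_j>m_{j-1}\ge j-1$. Finally, $d_q\ge m$ by Lemma~\ref{gram}.
\end{proof}

From now on, until Section~\ref{proofs}, assume \eqref{range}. Note that it implies
$r\le q-1$.

\begin{Lem}\label{step}
We have $m\le r$, and there is an index $j$ with $m<j\le q$ and $d_j=m$.
\end{Lem}

\begin{proof}
For $n\ge k$,
\[
\sum_{i=1}^n\min(i,k+1)=(k+1)n-\binom{k+1}2 .
\]
By \eqref{sum} and \eqref{range}, we cannot have $d_i\ge\min(i,r+1)$ for all $i$. So
$m\le r$. If no index $j$ exists, then $d_i\ge\min(i,m+1)$ for all $i$, and therefore
$m\le r-1$. But \eqref{embed} gives $s_{q-1}\le m(q-1)$. Hence
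\[
(m+1)(q-1)-\binom{m+1}2\le m(q-1).
\]
Thus $q-1\le\binom{m+1}2\le\binom r2$, contrary to \eqref{range}.
\end{proof}

Fix such a $j$. By Lemma~\ref{count}, $m_{j-1}=m$, and at least one of the following holds:
\begin{equation}\label{dich}
\text{(i) } j\ge3\text{ and }m_{j-2}=m;\qquad\text{(ii) } m_1=1.
\end{equation}
Indeed, if $m_1\ge2$, then $j\ge3$ and $m_{j-2}\ge\min(j-1,m)=m$.

\begin{Lem}\label{stable}
Let $C=\ker\lambda\subset L$ be a general isotropic flag of dimensions $j-1$ and $j$.
\begin{enumerate}
\item $L$ has a factorization, $B_L=B_C$, and \eqref{quot} is an isomorphism.
\item For a general functional $\mu$ on $C$, the vectors $\mu(c)\beta_C(c)$ span $B_C$.
Equivalently, the vectors $\beta_C(c)$ with $\mu(c)=1$ span $B_C$.
\end{enumerate}
\end{Lem}

\begin{proof}
We begin with (2). In case (i), the span contains $B_{\ker\mu}=B_C$, by the argument after
\eqref{quot}. In case (ii), $\mu(c)\beta_C(c)$ and $\beta_C(c)$ span the same line.

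For (1), it suffices to find a factorization with $\dim B_L=m$, since \eqref{quot} is then
a surjection between spaces of dimension $m$. For $j<q$ we already have one. Let $j=q$.
Since $d_q=m$, the proof of Lemma~\ref{gram} identifies $B_C$ with $W(L)/W(C)$, with inner
product $\Phi$. For $u\notin C$ put $\beta_\lambda(u)=\lambda(u)^{-1}[\nu(u)]\in B_C$. Then
\eqref{Phi} says that
\begin{equation}\label{a}
A(w,u)(\kappa)=(\beta_\lambda(w),\kappa\beta_\lambda(u))
\end{equation}
for the single value $\kappa=\overline{\lambda(w)}\lambda(u)$. Put $w=c+tv$ in
\eqref{Phi}, differentiate at $t=0$, and rescale $c$ using \eqref{sym}. This gives
\begin{equation}\label{b}
A(c,u)(\kappa)=(\beta_C(c),\kappa\beta_\lambda(u))\qquad(c\in C,\ \kappa\in\K).
\end{equation}
We must prove \eqref{a} for all $\kappa$.

In case (i), take a second general hyperplane $C'=\ker\lambda'$ and a general $w\in C'$. Put
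$D=C\cap C'$, so that $B_C=B_D=B_{C'}$. Applying \eqref{b} with $c\in D$ shows that
$\beta_\lambda=\beta_{\lambda'}$ and $\beta_\lambda(w)=\beta_{C'}(w)$. Then \eqref{b} for $C'$
is exactly \eqref{a}.

In case (ii), $\kappa\beta(u)=\beta(u)\chi_u(\kappa)$ holds in $B_{u\K}$, where
$\chi_u(\kappa)\in\F$ is nonzero for $\kappa\ne0$. The factorization on the plane spanned by
$w$ and $u$ gives $A(w,u)(\kappa)=A(w,u)(1)\chi_u(\kappa)$ for every $w$. By \eqref{b},
$\kappa\beta_\lambda(u)=\beta_\lambda(u)\chi_u(\kappa)$. So both sides of \eqref{a} are left
multiples of $\chi_u(\kappa)$. They agree at one nonzero $\kappa$, and hence at all $\kappa$.
\end{proof}

\section{Rigidity of the induced moduli map}\label{rigid}

\begin{Pro}\label{kernel}
There are a Hermitian bimodule $B$ of dimension $m$ and a rational map
$\beta\colon\cN\dashrightarrow B$ with $\beta(u\kappa)=\kappa^{-1}\beta(u)$ such that
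\[
h'(\nu(w),\nu(u))=(\beta(w),h(w,u)\beta(u)).
\]
On a general isotropic $L$ of dimension $j$, the pair $(B,\beta|_L)$ is a factorization.
\end{Pro}

\begin{proof}
Let $L$ and $w\in\cN$ be general. The functional $h'(\nu(w),\cdot)$ vanishes on
$W(L\cap w^\perp)$. By Lemma~\ref{stable}(1), there is a unique $\beta^L(w)\in B_L$ with
\begin{equation}\label{betaL}
K(w,u)=(\beta^L(w),h(w,u)\beta_L(u))\qquad(u\in L).
\end{equation}
By uniqueness, $\beta^L$ is rational and $\beta^L(w\kappa)=\kappa^{-1}\beta^L(w)$.

Suppose that $L\supset C\subset L'$ is a general configuration with $\dim C=j-1$ and
$\dim L'=j$. Identify $B_L=B_C=B_{L'}$. Restricting \eqref{betaL} to $u\in C$ and using
Lemma~\ref{stable}(2), we get $\beta^L=\beta^{L'}$.

For $n$ large, any two isotropic $j$-planes are joined by a chain
$L_0\supset C_1\subset L_1\supset\dots\subset L_n$. These chains form a connected analytic
manifold, and in almost every chain all the links are general. By Sard's theorem, a general
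pair $(L_0,L_n)$ is joined by such a chain. Fix a general $L_0$ and put $B=B_{L_0}$,
$\beta=\beta^{L_0}$. For general $L$ we obtain an isometry of bimodules $B_L\cong B$ which
carries $\beta^L$ to $\beta$.

Now differentiate \eqref{betaL} with respect to $w$ at a general point of $L$. We get
$A(w,u)(\kappa)=(\beta(w),\kappa\beta_L(u))$ for $w,u\in L$. Since $\beta_L$ spans $B$, it
follows that $\beta|_L=\beta_L$. Substituting this in \eqref{betaL} completes the proof.
\end{proof}

From now on, a regular vector is also required to lie in the domain of $\beta$. Put
\[
V=E\otimes B,\qquad\tilde\nu(u)=u\otimes\beta(u),\qquad
\psi_s=h_V(s,\tilde\nu(\cdot))\quad(s\in V).
\]
By Proposition~\ref{kernel}, $\nu$ and $\tilde\nu$ have the same Gram kernel. Since the forms
are indefinite, this does not yet relate them linearly. Let $\Psi$ be the
finite-dimensional space of all functions $\psi_s+h'(y,\nu(\cdot))$ with $s\in V$ and
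$y\in E'$. For a general flag $C=\ker\lambda\subset L$ of dimensions $j-1$ and $j$,
\eqref{embed} and Lemma~\ref{stable}(1) give:
\begin{itemize}
\item[$(*)$] If $\psi\in\Psi$ vanishes on $C$, then $\psi(u)=(b,\lambda(u)\beta(u))$ on $L$ for
some $b\in B$. Its derivative at $c\in C$ in a direction $v\in L$ is
$(b,\lambda(v)\beta(c))$. So if $\psi|_L$ vanishes to second order along $C$, it is zero.
\end{itemize}

\begin{Pro}\label{lift}
For a general isotropic $C$ of dimension $j-1$, the map $s\mapsto\psi_s$ is a bijection from
$V(C^\perp)$ onto $\{\psi\in\Psi:\psi|_C=0\}$.
\end{Pro}

\begin{proof}
Let $Y=(\cN\cap C^\perp)\setminus C$. This is the union of the sets $L\setminus C$ over all
isotropic $j$-planes $L\supset C$. It spans $C^\perp$, and its closure contains $C$. For
$u\in Y$, the space $u^\perp\subset T_u\cN$ maps onto $E/C^\perp$. So $Y$ is a submanifold of
$\cN$ with normal space $E/C^\perp$.

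For $s\in V(C^\perp)$, the derivative of $\psi_s$ at $c\in C$ in a direction $v\in C^\perp$ is
$h_V(s,v\otimes\beta(c))$. If $\psi_s=0$, this forces $s\in V(C)$. The normal derivative at
$u\in Y$ is then $h_V(s,\dot u\otimes\beta(u))$, which forces $s=0$. This proves injectivity.

For surjectivity we use the following remark. Let $b$ be a real-linear map from a subspace of
$E$ to $B$ with $b(v\kappa)=\bar\kappa b(v)$. Then $v\otimes b'\mapsto(b(v),b')$ is a
well-defined $\F$-linear functional, and so it is of the form $h_V(s,\cdot)$. Now let
$\psi\in\Psi$ vanish on $C$.

\emph{Step 1: reduction to $\psi|_Y=0$.} By $(*)$, for general $v\in Y$ there is $b(v)\in B$
with
\[
d\psi_c(v\kappa)=(b(v),\kappa\beta(c))\qquad(c\in C).
\]
These $v$ span $C^\perp$, and the $\beta(c)$ span $B$. So $b$ extends to a real-linear map on
$C^\perp$ which vanishes on $C$ and satisfies $b(v\kappa)=\bar\kappa b(v)$. The remark gives
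$s\in V(C^\perp)$ such that $\psi-\psi_s$ has zero derivative along $C$ in all directions of
$C^\perp$. By $(*)$, $\psi-\psi_s$ vanishes on a general $L\supset C$, and hence on $Y$.

\emph{Step 2: moving $C$.} Suppose that $\psi$ vanishes to order at least $k\ge1$ along $Y$. Let
$P_u$ be its normal Taylor term of degree $k$ at $u\in Y$, a homogeneous polynomial on
$E/C^\perp$. Write $E=(C\oplus C')\perp E_0$ with $C'$ isotropic, and identify $E/C^\perp$ with
$C'$. Let $L=C\oplus v\K$ be general, with $v\in E_0$. Choose an isotropic $v^*\in E_0$ with
$h(v^*,v)=1$, and put $\lambda=h(v^*,\cdot)|_L$. For $e\in C'$ define
\[
\xi u=e\,h(v^*,u)+v^*h(e,u).
\]
Then $\xi^2=0$ and $1+t\xi\in G$ for real $t$. For $u\in L$, let $\chi_e(u)$ be the coefficient
of $t^k$ in $\psi(u+t\xi u)$. This function is analytic at the regular vectors of $L$, and
$\chi_e(u)=P_u(e\lambda(u))$ for $u\notin C$.

We claim that $\chi_e\in\Psi|_L$. After clearing denominators, vanishing to order $k$ along $Y$
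is a system of linear conditions on $\Psi$ depending algebraically on $C$. As $C$ is general,
the solution spaces form a vector bundle near $C$. So $\psi$ extends to an analytic family
$\psi_t\in\Psi$ such that $\psi_t$ vanishes to order $k$ along $(1-t\xi)Y$. For regular
$u\in L\setminus C$ we have $t^{-k}\psi_t(u)\to\chi_e(u)$. The claim follows because $\Psi|_L$
is finite-dimensional.

For $c\in C$, the curve $c+t\xi c=c+tv^*h(e,c)$ lies in the closure of $Y$. Thus
$\chi_e|_C=0$. If $k\ge2$, then $d\psi$ also vanishes along this curve, so $\chi_e$ vanishes to
second order along $C$. By $(*)$, $\chi_e=0$. Since $e$ is arbitrary and $L$ is general, $P=0$.
By induction on $k$ and analyticity, \emph{an element of $\Psi$ which vanishes to second order
along $Y$ is zero.}

\emph{Step 3: the first normal derivative.} Let $k=1$. By $(*)$,
\[
P_u(e\lambda(u))=(b_L(e),\lambda(u)\beta(u))\qquad(u\in L\setminus C)
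\]
for a real-linear map $b_L\colon C'\to B$. Take a regular $c\in C$ with $h(e,c)=1$, and put
$u=c+tv\kappa$ with $\kappa\ne0$. Since $h(u,e)$ is real, $e$ is tangent to $\cN$ at $u$, and
\[
d\psi_u(e)=P_u(e)=(b_L(e\kappa^{-1}),\kappa\beta(u)).
\]
Letting $t\to0$ gives $d\psi_c(e)=(\bar\kappa\,b_L(e\kappa^{-1}),\beta(c))$. The left side
involves neither $L$ nor $\kappa$. By Lemma~\ref{stable}(2), the vector
$b(e)=\bar\kappa\,b_L(e\kappa^{-1})$ is independent of $L$ and $\kappa$ for general $e$, and so
for all $e$ by linearity. Hence $b(e\kappa)=\bar\kappa b(e)$, and $P_u(e)=(b(e),\beta(u))$ on $Y$.

The remark now gives $s\in V(C)$ such that $\psi-\psi_s$ vanishes to second order along $Y$. By
Step 2, $\psi=\psi_s$.
\end{proof}

Let $U\subset V$ be the span of all values of $\tilde\nu$, let $U(C)$ be the span of
$\tilde\nu(C)$, and put $S=U^\perp$.

\begin{Cor}\label{theta}
There is a form-preserving linear map $\theta\colon U\to E'$ with $\nu=\theta\circ\tilde\nu$.
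For general $C$ of dimension $j-1$,
\begin{equation}\label{UC}
U\cap V(C)=U(C),\qquad U+V(C)=V.
\end{equation}
Moreover, $\dim S\le\binom m2$.
\end{Cor}

\begin{proof}
By \eqref{embed}, each function $h'(y,\nu(\cdot))$ agrees on $C$ with some $\psi_s$. By
Proposition~\ref{lift}, it therefore agrees everywhere with some $\psi_{s'}$. So every linear
relation among the $\tilde\nu(u)$ holds among the $\nu(u)$. This defines $\theta$, which preserves
the forms by Proposition~\ref{kernel}.

Proposition~\ref{lift} also gives $U(C)^\perp=S\oplus V(C^\perp)$, which is equivalent to
\eqref{UC}. Finally, by Lemma~\ref{count},
\[
\dim S=\dim V(C)/U(C)=m(j-1)-s_{j-1}\le\sum_{i=1}^{j-1}\bigl(m-\min(i,m)\bigr)=\binom m2 .
\qedhere
\]
\end{proof}

\section{Recovering the map from its moduli map}\label{recover}

Let $X^\circ=\{x\in X:V(x)\cap S=0\}$. The spaces $V(x)\cap U=(V(x)+S)^\perp$ form a holomorphic
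vector bundle over $X^\circ$.

\begin{Lem}\label{inside}
The subvariety $X\setminus X^\circ$ has codimension at least two. For
$x\in\Omega\cap X^\circ$,
\begin{equation}\label{interp}
\theta(V(x)\cap U)\subset f(x).
\end{equation}
\end{Lem}

\begin{proof}
Let $C$ be general of dimension $j-1\le q-1$. If $x\supset C$, then $V(x)\subset V(C^\perp)$, so
$x\in X^\circ$ by \eqref{UC}. These $x$ form a compact subvariety of positive dimension. As $X$ has
Picard number one, $X\setminus X^\circ$ contains no divisor.

Let $\mathcal P(x)$ be the $\F$-stable complex span of the $\tilde\nu(\sigma)$, over all
$\sigma\subset x$ at which $\nu$ and $\tilde\nu$ are holomorphic. Then
$\mathcal P(x)\subset V(x)\cap U$. For $x\in\Omega$ we have $\theta\mathcal P(x)\subset f(x)$, by
Lemma~\ref{nu}.

Take $x\in\partial\Omega$ containing $C$, a regular $c\in C$, and $v\in x$. The module
$\sigma_z\subset x$ generated by $c+zv$ satisfies $\tilde\nu(\sigma_z)=(c+zv)\otimes b(z)$ with
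$b(0)=\beta(c)$. Differentiating at $z=0$ gives $v\otimes\beta(c)\in\mathcal P(x)+V(C)$. Hence
$\mathcal P(x)+V(C)=V(x)$. Since $\mathcal P(x)\supset U(C)=U\cap V(C)$, we get
$\mathcal P(x)=V(x)\cap U$. By semicontinuity this equality holds near $x$. So \eqref{interp} holds
on a nonempty open subset of $\Omega$, and the identity theorem finishes the proof.
\end{proof}

Let $V^-$ be $V$ with the opposite form. The graph $\Lambda\subset V^-\oplus E'$ of $\theta$ is
isotropic. Put $E''=\Lambda^\perp/\Lambda$, and write $[v,y]$ for the class of
$(v,y)\in\Lambda^\perp$. For $x\in\Omega\cap X^\circ$ define
\[
\varphi(x)=\pi_\Lambda(V(x)\oplus f(x)).
\]
By \eqref{interp}, $(V(x)\oplus f(x))\cap\Lambda\cong V(x)\cap U$ has constant dimension. So
$\varphi$ is a holomorphic family of Lagrangians of $E''$. Its positivity is not formal, because
$V(x)$ is negative in $V^-$.

\begin{Lem}\label{redheffer}
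The map $\varphi$ extends to a holomorphic map $\Omega\to\overline{\Omega(E'')}$.
\end{Lem}

\begin{proof}
Take a curve \eqref{disc} with $L=C$ of dimension $j-1$, and move it by a general element of $G$.
By Lemma~\ref{inside}, and since $G$ is Zariski dense in $G^\C$, the moved curve lies in $X^\circ$.
Moreover, $C_\tau$ satisfies \eqref{UC} for almost every real $\tau$. Let $\Delta$ be the disc in
which the curve meets $\Omega$. Such discs cover a dense subset of $\Omega$. By Riemann's extension
theorem, it suffices to prove that $H\ge0$ on $\varphi(x)$ for $x\in\Delta$.

Consider the compact set of pairs $(x,\mathsf y)\in\overline\Delta\times\overline{\Omega'}$ with
$\theta(V(x)\cap U)\subset\mathsf y$. Fix $\mathsf y_0\in\Omega'$, and on this set put
\[
\varphi(x,\mathsf y)=\pi_\Lambda(V(x)\oplus\mathsf y),\qquad
T(x)=\pi_\Lambda(V(x)\oplus\bar{\mathsf y}_0).
\]
Then $H\le0$ on $T(x)$. We have $\mathsf y\cap\bar{\mathsf y}_0=0$ and
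$\ker\theta\subset S$, so $(V(x)\oplus\bar{\mathsf y}_0)\cap\Lambda=0$. Thus both Lagrangians
depend continuously on the pair.

They are also transversal. Suppose $[v,y]=[v',y']$ with $v,v'\in V(x)$, $y\in\mathsf y$ and
$y'\in\bar{\mathsf y}_0$. Then $y-y'=\theta(v-v')\in\mathsf y$, so $y'=0$. Hence
$v'\in S\cap V(x)=0$.

Next, suppose that $x=x_\tau$ with $\tau$ real and that $C_\tau$ satisfies \eqref{UC}. Then
$V(x)=(V(x)\cap U)+V(C_\tau)$. So each element of $\varphi(x,\mathsf y)$ is of the form $[v,y]$ with
$v\in V(C_\tau)$ and $y\in\mathsf y$. Since $H(v)=0$, we have $H\ge0$ on $\varphi(x,\mathsf y)$.

Choose $z_0\in\Omega(E'')$ and split $E''_\C=z_0\oplus\bar z_0$, with the norms given by $\pm H$.
By transversality we can write
\[
T=\{(\Theta\eta,\eta):\eta\in\bar z_0\},\qquad
\varphi=\{(\zeta+\Theta\Gamma\zeta,\Gamma\zeta):\zeta\in z_0\},
\]
where $\|\Theta\|\le1$, and $\Gamma$ is bounded by compactness. With $\mathsf y=f(x)$, both
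$\Theta$ and $\Gamma$ become bounded holomorphic functions on $\Delta$. Almost everywhere on
$\partial\Delta$, their boundary values satisfy
\[
\|\Theta\Gamma\zeta\|\le\|\Gamma\zeta\|\le\|\zeta+\Theta\Gamma\zeta\|.
\]
This implies $\operatorname{Re}(I+\Theta\Gamma)\ge\frac12I$ there, and hence on $\Delta$ by the
Poisson formula. So $\varphi$ is the graph of the bounded holomorphic function
$\Gamma(I+\Theta\Gamma)^{-1}$. Its boundary values are contractions, and therefore so are all its
values.
\end{proof}

\section{Proof of Theorems}\label{proofs}

\subsection{Proof of Theorem~\ref{main}}
Put $\hat E=V\oplus E''$. The map
\[
\Lambda^\perp\to\hat E,\qquad(v,y)\mapsto(v,[v,y]),
\]
is injective, and it pulls the form of $\hat E$ back to $h'$ in the variable $y$. The projection
$\Lambda^\perp\to E'$ is onto, because $\Lambda\cap E'=0$, and its kernel is $S\oplus0$. Let
$R\subset\hat E$ be the image of this kernel. We have
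\[
\dim\Lambda^\perp=\dim E'+\dim S,\qquad\dim\hat E=\dim E'+2\dim S.
\]
So the image of $\Lambda^\perp$ is $R^\perp$, and $R^\perp/R\cong E'$. By Corollary~\ref{theta},
$\dim R\le\binom m2$. The image of $\Lambda$ is $U\oplus0$, so $\tilde\nu(u)\in R^\perp$. This gives
\eqref{incid} for general $\ell$, and hence for all $\ell$.

Let $x\in\Omega\cap X^\circ$ and $y\in f(x)$. By \eqref{interp}, the functional
$\omega'(y,\theta\,\cdot)$ on $U_\C$ vanishes on $V(x)\cap U$. It therefore extends to a functional
on $V_\C$ that vanishes on $V(x)$, and such a functional is represented by some $v\in V(x)$. Then
$(v,y)\in\Lambda^\perp$ and $(v,[v,y])\in V(x)\oplus\varphi(x)$. Thus
\begin{equation}\label{final}
f(x)=\pi_R(V(x)\oplus\varphi(x)),
\end{equation}
since the left side is contained in the right side and both are Lagrangian.

It remains to replace $\varphi$ by a map into an open domain. The isotropic space
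$Q=\varphi(x)\cap E''$ is independent of $x$. Put $E_2=(Q^\perp\cap E'')/Q$ and
$F_2(x)=\varphi(x)/Q\in\Omega(E_2)$. A nonzero vector of $Q\cap R^\perp$ would give a nonzero real
vector of $f(x)$. So $Q\cap R^\perp=0$, or equivalently $Q^\perp+R=\hat E$.

Let $R_1=R\cap Q^\perp$, which embeds in $Q^\perp/Q=V\oplus E_2$. Both $R^\perp/R$ and the reduction
of $V\oplus E_2$ along $R_1$ are identified with $(R^\perp\cap Q^\perp)/R_1$. Since
$V(x)\oplus\varphi(x)\subset Q^\perp$, equation \eqref{final} becomes
$f(x)=\pi_{R_1}(\rho_B(x)\oplus F_2(x))$. By continuity this holds on all of $\Omega$. The dimension
bound and \eqref{incid} pass to $R_1$. \qed

\subsection{Proof of Theorem~\ref{first}}
If $q'\le q$, apply Tsai's theorem. Otherwise $q'>q\ge3$, so $\Omega'$ has type I, II or III. If
$\Omega$ also has one of these types, Theorem~\ref{main} with $r=1$ gives $m=1$ and $R=0$, as
required. Note that $m=1$ forces $\dim_\R\K\le\dim_\R\F$.

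The remaining case is $\Omega=D^{VI}$, of dimension $27$ and rank $3$, with $q'=4$. We show that no
proper map exists. Assume $f(0)=0$, and let $\|\cdot\|$ denote the norms whose unit balls are the two
domains. The domain $D^{VI}$ contains a totally geodesic linear slice $D^{II}_6$ of rank $3$, and
every vector lies in a translate of this slice under the isotropy group. Apply the previous case to
each translate. We find that $\Omega'=D^{II}_n$ with $n\in\{8,9\}$, and that on the translate
$f(Z)=\diag(Z,F_2(Z))$ up to isotropy. Here $F_2(0)=0$, and $F_2$ takes values in the ball
$D^{II}_{n-6}$. By the Schwarz lemma, $df_0$ preserves $\|\cdot\|$.

Let $e_1,e_2$ be unit vectors along two factors of a maximal polydisc of the slice. Since
$\|e_1\pm e_2\|=1$, the parallelogram law gives $\|(dF_2)_0(e_i)\|<1$ for some $i$. Then $e_i$ and
$df_0(e_i)$ are smooth boundary points. The Levi form of $\partial\Omega$ at $e_i$ is the pull-back
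of the Levi form of $\partial\Omega'$ under $df_0$. At a smooth boundary point, the rank of the Levi
form is the dimension of the domain, minus one, minus the dimension of a maximal boundary component.
This is $27-1-10=16$ for $D^{VI}$ and $2(n-2)\le14$ for $D^{II}_n$, a contradiction. \qed

\subsection{Sharpness}
Let $f=\pi_R\circ\rho_B$ satisfy the hypotheses of Lemma~\ref{proper}. For general $\ell$, the space
$N(\ell)$ in the proof of Lemma~\ref{nu} is
\begin{equation}\label{N}
N(\ell)=\text{the image of }V(\ell)\cap R^\perp\text{ in }R^\perp/R.
\end{equation}
Indeed, $V(\sigma)\cap R^\perp$ maps into $f^\sharp(\sigma)$. Conversely, let
$x\in\overline\Omega$ with $x\cap E=\ell$. Then $V(x)\cap R=0$, so $f$ extends continuously to $x$,
and $f^\sharp(\ell)\subset f(x)$. The $H$-null vectors of $f(x)$ come from $V(\ell)\cap R^\perp$.

\begin{Pro}\label{sharp}
Let $p\ge q\ge\max(3,r+1)$. There is a proper holomorphic map from $D^I_{p,q}$ to a type I domain of
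rank $(r+1)q-\binom{r+1}2$ which has no representation \eqref{form}, \eqref{incid} with $m\le r$.
\end{Pro}

\begin{proof}
Take $\K=\F=\C$ and $B=\C^{r+1}$ with orthonormal basis $(e_a)$. Let $n_1,\dots,n_{r+1}$ be a basis
of an isotropic subspace of $E$, and let $R$ be spanned by the vectors
$n_a\otimes e_b-n_b\otimes e_a$. Then $R$ is isotropic of dimension $\binom{r+1}2$, so $R^\perp/R$ has
the required Witt index. Also $R$ meets no $V(\ell)$. For general $u$, the space
$V(u\K)\cap R^\perp$ is spanned by $u\otimes\sum_ae_ah(n_a,u)$. By Lemma~\ref{proper},
$f=\pi_R\circ\rho_B$ is proper. By \eqref{N}, $\nu$ is unique up to a scalar factor. Its kernel
$A(w,u)(1)$ has rank $r+1$ on a general maximal isotropic subspace.

A representation with a bimodule $B'$ would give, by \eqref{incid}, a nonzero rational section
$u\otimes\beta'(u)$ whose image in $E'$ lies in $N$. This image has Gram kernel
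$(\beta'(w),h(w,u)\beta'(u))$, which is not identically zero. So it is a nonzero multiple of $\nu$,
and $r+1\le\dim B'$.
\end{proof}

\subsection{Proof of Theorem~\ref{critical}}
Apply Theorem~\ref{main} with $r=2$. If $m=1$, then $f$ is diagonal. If $m=2$, the Witt index of
$V\oplus E_2$ is $q'+\dim R\le2q$, while that of $V$ is at least $2q$. So $\dim R=1$ and
$\Omega(E_2)$ is a point. This proves the first statement.

Now let $f\colon D^I_{p,q}\to D^I_{2p-1,2q-1}$ with $p>q$ and $m=2$. Counting dimensions gives
$E_2=0$. Since $V$ has Witt index $2q<p+q$, we may take $V=E\otimes\C^2$ and
$\rho_B(Z)=\diag(Z,Z)$. The line $R$ is spanned by an isotropic vector
$n_1\otimes e_1+n_2\otimes e_2$. Isotropy means that the Hermitian Gram matrix of $n_1,n_2$ has trace
zero. By Witt's theorem there are three such lines up to $G\times U(2)$:
\begin{enumerate}
\item[(a)] $n_2=0$ and $n_1$ is isotropic;
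\item[(b)] the Gram matrix is $\diag(1,-1)$;
\item[(c)] $n_1,n_2$ span an isotropic plane.
\end{enumerate}
Case (a) gives a diagonal map. Cases (b) and (c) give proper maps by Lemma~\ref{proper}. In case (b),
let $W_{11}$ in \eqref{schur} be the entry of $\diag(Z,Z)$ lying in the first row of one block and the
first column of the other. We obtain the generalized Whitney map of \cite{S1},
\[
Z\longmapsto\begin{pmatrix}Z_{\bullet1}Z_{1\bullet}&Z''\\ Z'&0\end{pmatrix},
\]
where $Z'$ and $Z''$ are $Z$ with its first row and its first column deleted, respectively.

In cases (b) and (c), by \eqref{N}, $N(u\K)$ is for general $u$ the line spanned by the class of
\[
u\otimes\bigl(e_1h(n_2,u)-e_2h(n_1,u)\bigr).
\]
This line fails to extend continuously exactly at the isotropic lines in $\{n_1,n_2\}^\perp$. These
lines span $\{n_1,n_2\}^\perp$, which is nondegenerate in case (b) and degenerate in case (c). For a
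diagonal map, $N$ contains a line depending continuously on all of $M$. So the two maps are
inequivalent, and neither is diagonal. \qed

\subsection{Proof of Theorem~\ref{nonex}}
Here $\K=\mathbb H$, $\F=\R$ and $q=[n/2]\ge3$. Every nonzero bimodule has dimension at least $4$, so
$m_1\ge4$. Lemma~\ref{count} and \eqref{sum}, which do not use \eqref{range}, give
$q'\ge1+4(q-1)$.

For sharpness let $n=2q$ and $B=\mathbb H$. Then $V$ is $E$ viewed as a real symplectic space, of Witt
index $4q$. Choose an orthogonal basis $(n_a)$ of $E$ with $h(n_a,n_a)=i$, and let $R$ be the real span
of $n_1,n_2,n_3$. This space is isotropic for $\omega$ and contains no nonzero $h$-isotropic vector.
Condition \eqref{incid} holds because $\dim R<\dim B$. By Lemma~\ref{proper}, $\pi_R\circ\rho_B$ is a
proper map $D^{II}_{2q}\to D^{III}_{4q-3}$. \qed

\end{document}
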